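\documentclass[leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[Commutators in division algebras over number fields]{Commutators in
division algebras of large prime degree over number fields}
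\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 16K20, 17B20. Secondary: 11P55, 11F70, 14G12.}
\keywords{additive commutators; bracket width of simple Lie algebras;
Hasse principle; Hecke points; circle method}

\begin{abstract}
Let $D$ be a central division algebra of prime degree $n$ over a number
field. It is shown that if $n$ exceeds an absolute constant, then every
element $z\in D$ of reduced trace zero is a single commutator $xy-yx$.
Thus every element of the anisotropic simple Lie algebra $[D,D]$ is a
single bracket.

This is deduced from a local-global principle for making a conjugate of
$z$ orthogonal to a suitable maximal subfield. The principle is proved by
the circle method, applied to the conjugates of $z$ having a prescribed
large denominator.
\end{abstract}
\maketitle

To describe homomorphic images of direct products, Bergman and Nahlus
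\cite[\S5]{BN} need to know how many brackets it takes to write an element
of a finite-dimensional simple Lie algebra. Two suffice over infinite
fields of characteristic other than $2$ and $3$ \cite[Theorem~26]{BN1}, and
one suffices for split algebras in characteristic $0$ \cite{Brown}. They
point out that no element needing two was known.

For inner forms of $\mathfrak{sl}_n$ this is an older question of Amitsur
and Rowen \cite{AR}: is every element of reduced trace zero in a central
simple algebra a commutator? They proved this for noncentral elements of
algebras that are not division algebras, and in degrees $2$ and $3$. Jang
\cite{Jang} has recently found a counterexample of degree $4$ over a field
of iterated Laurent series. To our knowledge the question has not been
settled in any prime degree $\geq5$, even over $\Q$.
Theorem~\ref{T.main} below answers it affirmatively, over all number
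fields, for all primes $n>10^{23}$.

Several ideas in the proof have precedents. Equidistribution of Hecke
points is obtained from a spectral gap, as in \cite{COU}. The circle method
is applied to an orbit by factoring group elements, as in \cite{BK}. That a
large Fourier coefficient of a matrix random walk forces a rational
approximation is the theme of \cite{BFLM}. Our mean value estimate is
modeled on the $p$-adic iteration used for Vinogradov's theorem
\cite[Chapter~5]{Vaughan}. What we need beyond these is a saving whose
exponent is proportional to $n^2$, the number of equations being
proportional only to~$n$.

\section{Definitions, and first results}\label{S.first}

\begin{definition}\label{D.basic}
Until the end of \S\ref{S.back}, $F$ is a number field of degree $d$, $D$ is
a central division $F$-algebra of odd prime degree $n$, and $z\neq0$ is an
element of $\g=\ker(\Trd)\subseteq D$. We put $G=\SL_1(D)$ and write
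$g\cdot y=gyg^{-1}$.

Given a maximal subfield $K\subseteq D$, we let $\kk=K\cap\g$, let
$\pi:\g\to\kk$ be the projection orthogonal for the form $\Trd(xy)$, and
define the $F$-variety
\[
Z\ =\ \{g\in G\mid \pi(g\cdot z)=0\}.
\]
We put $N=\dim_\Q\g=d(n^2-1)$ and $\rho=\dim_\Q\kk=d(n-1)$.
\end{definition}

A subscript $v$ denotes completion at a place $v$ of $F$, and a subscript
$\R$ denotes $\otimes_\Q\R$. Since $n$ is prime, each $D_v$ is either split
or a division algebra. Since $n$ is odd, it is split for archimedean $v$.

\begin{lemma}\label{L.perp}
If $Z(F)\neq\emptyset$, then $z$ is a commutator in $D$.
\end{lemma}

\begin{proof}
By hypothesis $z$ is orthogonal to a conjugate $F(x)$ of $K$. The
orthogonal complement of $[x,D]$ is the centralizer of $x$, which is
$F(x)$. So $z\in[x,D]$.
\end{proof}

\begin{lemma}\label{L.smooth}
For every place $v$, the map $G(F_v)\to\kk_v$, $g\mapsto\pi(g\cdot z)$, is
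a submersion at each point of $Z(F_v)$.
\end{lemma}

\begin{proof}
Let $g\in Z(F_v)$ and $z'=g\cdot z$. If $w\mapsto\pi([w,z'])$ is not onto,
then a nonzero element of $\kk_v$ commutes with $z'$. Over an algebraic
closure, one of its spectral idempotents $e\neq0,1$ commutes with $z'$ and
satisfies $\Tr(ez')=0$. So a nonempty proper subset of the eigenvalues of
$z$ has sum zero.

The Galois group of the characteristic polynomial of $z$ over $F$ contains
an $n$-cycle $\sigma$. Thus $h(\sigma)z_0=0$, where $z_0$ is an eigenvalue
and $h$ is the sum of a nonempty proper subset of $1,X,\dots,X^{n-1}$. As
$n$ is prime, $h$ is prime to $X^n-1$ in $\Q[X]$. Hence $z_0=0$, a
contradiction.
\end{proof}

We shall use the following further notation. Fix a maximal order
$\OO\subseteq D$ and put $V=\OO\cap\g$. Let $V^*\supseteq V$ be the dual
lattice in $\g$ for $\langle x,y\rangle=\Tr_{F/\Q}\Trd(xy)$, and put
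$\Lambda=\kk\cap V^*$. For finite $v$, let $O_v$ be the valuation ring,
$\varpi$ a uniformizer, $q=q_v$ the order of the residue field, and
$U_v=G(F_v)\cap\OO_v$. Put $U=\prod U_v$. We write $e(t)=\exp(2\pi it)$,
also for $t\in\Q_p/\Z_p\subseteq\Q/\Z$. For a probability measure $\mu$ on
$V_v$ or on $\g_\R$ we put
$\hat\mu(a)=\int e(\langle a,y\rangle)\,d\mu(y)$. Finally, we fix a
submultiplicative norm $|\ |$ on $D_\R$.

Constants implied by $O(\ )$, $\ll$ and $\asymp$ may depend on $F$, $D$,
$\OO$, $K$, $z$, and the function $f_S$ introduced in \S\ref{S.sums}. In
particular they may depend on~$n$.

\section{Solutions over local fields}\label{S.local}

\begin{lemma}\label{L.split}
If $D_v$ is split, then for every $K$, some $D_v^\times$-conjugate of $z$
is orthogonal to $K_v$.
\end{lemma}

\begin{proof}
We may take $K_v=F_v[x]$, with $x$ a companion matrix having ones on its
subdiagonal. If $w$ is strictly upper triangular and $1\leq m<n$, then
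$\Tr(wx^m)$ is the sum of the entries on the $m$-th superdiagonal of $w$,
plus terms involving only earlier superdiagonals. Choose a first
superdiagonal with nonzero entries and sum zero, and then choose the others
in succession. This gives a regular nilpotent $w\in K_v^\perp$.

The map $K_v^\perp\to F_v^{n-1}$, $y\mapsto(\Tr\,y^2,\dots,\Tr\,y^n)$, is a
submersion at $w$. For otherwise a nontrivial linear combination of
$w,\dots,w^{n-1}$ would be a nonzero nilpotent element of $K_v$. So the
image of this map contains a neighborhood of $0$, and by homogeneity the
map is onto. Thus $K_v^\perp$ contains an element with the same separable
characteristic polynomial as~$z$.
\end{proof}

Local division algebras have been considered before (cf.\ \cite{RR}), and
we claim no novelty for the next lemma.

\begin{lemma}\label{L.division}
If $D_v$ is a division algebra, then $z$ is orthogonal to some maximal
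subfield of $D_v$.
\end{lemma}

\begin{proof}
It suffices to write $z=[x,y]$ in $D_v$, for then $z\perp F_v(x)$. We have
$D_v=\bigoplus_{i=0}^{n-1}E\Pi^i$, with $E/F_v$ unramified of degree $n$,
$\Pi^n=\varpi$, and $\Pi$ inducing a generator $\sigma$ of the Galois group
of $E$. The associated graded ring is
$\Gamma=\bigoplus_{i\in\Z}\bar E\Pi^i$. Its ring of central fractions
$\Delta$ is a division algebra of degree $n$. The leading term of an
element of $\g_v$ lies in $\Gamma_0=\Gamma\cap\ker(\Trd_\Delta)$.

The leading term $c\Pi^i$ of $z$ is a commutator $[\bar x,\bar y]$ of
homogeneous elements. Indeed, if $n\nmid i$ we may take for $\bar x$ a
generator of the residue field extension. If $n\mid i$, then
$c=\sigma(b)-b$ for some $b\in\bar E$, and $c\Pi^i=[\Pi,b\Pi^{i-1}]$.

Since $n$ is prime, the noncommuting elements $\bar x,\bar y$ generate
$\Delta$ over its center. Taking orthogonal complements, we get
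$[\bar x,\Delta]+[\Delta,\bar y]=\ker(\Trd_\Delta)$. Nonzero homogeneous
central elements of $\Gamma$ are invertible, so it follows that
$[\bar x,\Gamma]+[\Gamma,\bar y]=\Gamma_0$.

Let $x,y$ have leading terms $\bar x,\bar y$, and let $\nu$ be the
valuation with $\nu(\Pi)=1$. If $\nu(z-[x,y])=m>\nu(z)$, we can therefore
cancel the leading term of the error by adding to $x$ and $y$ elements of
valuations at least $m-\nu(y)$ and $m-\nu(x)$. The commutator of these two
corrections has valuation $>m$. Now repeat, and pass to the limit.
\end{proof}

Call a finite place $v$ \emph{good} if $v\nmid n$, $\OO_v\cong M_n(O_v)$,
$V_v^*=V_v$, and both $K_v\cap\OO_v$ and $O_v[z]$ are \'etale subalgebras
of $\OO_v$. Almost all places are good. For $a\in\kk$ define
\begin{equation}\label{d.H}
\OO_a=\{w\in\OO\mid[a,w]\in\OO\},\qquad H(a)=[\OO:\OO_a].
\end{equation}
Then $\OO_a$ is an order. Define $H_v(a)$ in the same way for $a\in\g_v$.
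If $v$ is good and $a\in\kk_v$ has eigenvalues $a_1,\dots,a_n$, then on
diagonalizing over an unramified extension we find
\begin{equation}\label{d.Hv}
H_v(a)=\textstyle\prod_{i\neq i'}\max(1,|a_i-a_{i'}|_v),
\qquad\text{where }|\varpi|_v=q^{-1}.
\end{equation}

The orbit of $a$ in $\g_v/V_v$ under $U_v$ has at least $H_v(a)/4$
elements. Indeed, it is also an orbit of $\GL_n(O_v)$, because the norm is
surjective on the units of $K_v$. That group occupies more than a quarter
of $\OO_v$, while the stabilizer of $a$ lies in an additive subgroup of
index $H_v(a)$. The same argument applies to $\varpi^{-j}z$.

The \emph{level} of $a\in\kk_v/\Lambda_v$ will mean the least $j\geq0$ with
$\varpi^ja=0$. Let $\mu$ be a $U_v$-invariant probability measure on $V_v$,
and let $m_j$ be the largest mass it gives to a coset of $\varpi^jV_v$.
Since $\hat\mu$ is constant on orbits, Parseval's identity on
$V_v/\varpi^jV_v$ shows that for good $v$,
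\begin{equation}\label{d.Parseval}
|\hat\mu(a)|^2\ \leq\ 4\,q^{j(n^2-1)}m_j/H_v(a)
\qquad\text{if $a$ has level $j$.}
\end{equation}

\begin{lemma}\label{L.good}
Assume $n\geq20$, and let $\mu_v$ be the invariant probability measure on
$U_v\cdot z$. Then for almost all $v$,
\begin{equation}\label{d.good}
\textstyle\sum_{0\neq a\in\kk_v/\Lambda_v}|\hat\mu_v(a)|\ \leq\ q_v^{-2},
\end{equation}
and $Z(F_v)$ meets $U_v$.
\end{lemma}

\begin{proof}
Let $v$ be good, and let $a$ have level $j\geq1$ and $H_v(a)=q^h$. For
$t\geq1$ define an equivalence relation by putting $i\sim_t i'$ if
$|a_i-a_{i'}|_v<q^t$, and let $c_t$ be its number of classes. Since $a$ has
trace zero and $v\nmid n$, we have $c_t>1$ exactly when $t\leq j$. By
(\ref{d.Hv}), $h$ is the sum over $t$ of the numbers of inequivalent
ordered pairs. Hence
\[
h\geq2j(n-1),\qquad h\geq n\textstyle\sum_t(c_t-1).
\]
For $\mu_v$ we have $m_j\leq4q^{-jn(n-1)}$. So (\ref{d.Parseval}) and the
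first inequality give $\hat\mu_v(a)\ll q^{-h/4}$.

For given $h$ there are at most $C^{h/n}$ sequences of relations $\sim_t$,
with $C$ depending only on $n$. Given such a sequence, the elements of
$\kk_v$ with $|a_i-a_{i'}|_v<q^t$ whenever $i\sim_ti'$ form a lattice
containing $\Lambda_v$. Its index is at most
$q^{\sum(c_t-1)}\leq q^{h/n}$, as one sees over an unramified extension
splitting $K_v$. So the sum in (\ref{d.good}) is
$\ll\sum_{h\geq n}(Cq)^{h/n}q^{-h/4}\ll q^{-3}$ for large $q$.

By Fourier inversion, (\ref{d.good}) shows that $\pi_*\mu_v$ has a
continuous density which is positive at $0$. So $0$ lies in the compact set
$\pi(U_v\cdot z)$.
\end{proof}

\begin{definition}\label{D.adm}
The field $K$ is \emph{admissible} if the Galois group of its normal
closure over $F$ is $2$-transitive, and a positive proportion of the
rational primes $p$ satisfy
\begin{equation}\label{d.inert}
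\text{$p$ splits completely in $F$, and every place $v\mid p$ is inert
in $K$.}
\end{equation}
\end{definition}

\begin{proposition}\label{P.local}
Assume $n\geq20$. There is an admissible $K$ such that, after $z$ is
replaced by a $D^\times$-conjugate, $Z(F_v)\neq\emptyset$ for all $v$.
\end{proposition}

\begin{proof}
By weak approximation in $D$ and Krasner's lemma, we can prescribe the
isomorphism type of $K_v\subseteq D_v$ at finitely many places. At the
nonsplit places take the fields of Lemma~\ref{L.division}. At one split
finite place take the product of $F_v$ and an unramified field of degree
$n-1$; this forces $2$-transitivity. For one further prime $p$ that splits
completely in $F$, take an unramified field at each $v\mid p$. By
Chebotarev's theorem, $K$ is then admissible.

The last three lemmas and the Skolem--Noether theorem give an adele
$g\in D^\times(\A)$ with $g_v\cdot z\perp K_v$ for all $v$. The extension
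$K/F$ has no nontrivial abelian subextension. So the norm limitation
theorem of class field theory gives $\Nrd(g)=c\,N_{K/F}(\kappa)$, with
$c\in F^\times$ and $\kappa$ an idele of $K$. By the Hasse--Schilling
theorem, $c=\Nrd(\delta)$ for some $\delta\in D^\times$. Then
$\kappa^{-1}g\delta^{-1}$ lies in $G(\A)$, and carries $\delta\cdot z$ into
$K_v^\perp$ at every place.
\end{proof}

\section{Conjugates with a denominator at one large prime}\label{S.prime}

From here through \S\ref{S.back} we fix
\begin{equation}\label{d.constants}
k=30000,\qquad\varepsilon=1/(4k),\qquad l=8000\,\varepsilon^{-2},
\qquad\text{and assume }n>10^{23}.
\end{equation}
In this section $p$ is a sufficiently large prime satisfying
(\ref{d.inert}), and $v\mid p$. Thus $v$ is good and $U_v=\SL_n(\Z_p)$. Put
\[
s=(n-1)/2,\qquad \tau=\mathrm{diag}(p^{-1}I_s,\,1,\,pI_s).
\]
We let $\lambda_v$ be the law of
\begin{equation}\label{d.y}
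y=p^2\,(u\tau u')\cdot z\ \in\ V_v,
\end{equation}
where $u,u'$ are independent uniformly distributed elements of $U_v$. We
shall show that a sum of $l$ such elements is well spread out. It is
essential that $l$ does not depend on~$n$.

\begin{lemma}\label{L.rank}
Let $\xi\in M_n(\F_p)$ satisfy $\mathrm{rank}(\xi-c)\geq4t$ for all
$c\in\F_p$, and let $X\subseteq\F_p^n$ be a uniformly random subspace of
dimension $r$, where $1\leq t\leq r\leq n/2$. Then
$\dim(X+\xi X)\geq r+t/4$, except with probability $O(p^{-t^2/4})$.
\end{lemma}

\begin{proof}
Choose random vectors $x_1,\dots,x_r$ independently. They are linearly
independent with probability $>1/4$, and their span is then uniformly
distributed. So we may work with this span.

Let $E_i$ be spanned by $x_1,\xi x_1,\dots,x_i,\xi x_i$. We have
$\dim E_i=\dim E_{i-1}+2$ unless $x_i$, or $(\xi-c)x_i$ for some $c$, lies
in $E_{i-1}$. For $i\leq t$ this failure has conditional probability
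$O(p^{-2t})$. For $i>t$, the vector $x_i$ lies in the span of $E_t$ and the
earlier vectors with conditional probability at most
$p^{r+t-n}\leq p^{-t}$. So outside an event of probability
$O(p^{-t^2/4})$, there are at most $t/4$ failures of each kind. In that
case $\dim(X+\xi X)\geq 3t/2+(r-t)-t/4$.
\end{proof}

\begin{lemma}\label{L.spread}
Let $y_1,\dots,y_l$ be independent with law $\lambda_v$, and let
$1\leq j\leq4$. Then $y_1+\dots+y_l$ lies in any given coset of $p^jV_v$
with probability $O(p^{-j(1-\varepsilon)(n^2-1)})$.
\end{lemma}

\begin{proof}
Put $t=\lfloor\varepsilon n/10\rfloor\geq\varepsilon n/20$, and let bars
denote reduction modulo $p$. In (\ref{d.y}), $\bar y$ is the conjugate by
$\bar u$ of the upper right $s\times s$ block of $\bar u'\cdot\bar z$,
padded with zeros. Let $X$ be the image under $\bar u'^{-1}$ of the span of
the last $s$ basis vectors. The block in question has rank at least
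$\dim(X+\bar zX)-s-1$. As $\bar z$ has distinct eigenvalues,
Lemma~\ref{L.rank} with $4t+4$ in place of $t$ shows that this rank is
$\geq t$, except with probability $O(p^{-t^2/4})$.

Call $\xi\in\mathfrak{sl}_n(\F_p)$ \emph{thin} if
$\mathrm{rank}(\xi-c)<4t$ for some $c\in\F_p$. There are $O(p^{8tn+1})$
thin matrices. Given $u'$, the image of $\bar y$ is a uniformly random
subspace of dimension $\leq s$, and any matrix commuting with $\bar y$
preserves it. So by Lemma~\ref{L.rank}, a given $\xi$ which is not thin
commutes with $\bar y$ with probability $O(p^{-t^2/4})$. Hence, outside an
event of probability
\[
O(p^{n^2-lt^2/4})=O(p^{-4n^2}),
\]
the common centralizer of $\bar y_1,\dots,\bar y_l$ in
$\mathfrak{sl}_n(\F_p)$ consists of thin matrices. It then has dimension at
most $8tn+1\leq\varepsilon(n^2-1)$.

Now fix $u'_1,\dots,u'_l$, and regard $\sum y_i$ as a polynomial function
of $(u_1,\dots,u_l)\in\SL_n^l$. The image of its differential modulo $p$ is
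$\sum_i[\mathfrak{sl}_n,\bar y_i]$, the orthogonal complement of the common
centralizer. So outside the above event the differential has rank at least
$r=(1-\varepsilon)(n^2-1)$. The points of a given fiber modulo $p$ at which
this holds lie on components of codimension $\geq r$. The total degree of
these components is bounded independently of $p$, so such points have
probability $O(p^{-r})$. At such a point, each further power of $p$ imposes
at least $r$ independent linear conditions on the next $p$-adic digits of
the $u_i$. The lemma follows.
\end{proof}

\begin{lemma}\label{L.Hecke}
$\sum_{0\neq a\in\kk_v/\Lambda_v}|\hat\lambda_v(a)|\ll p^{-1}$.
\end{lemma}

\begin{proof}
If $a$ has level $j\geq1$, then $p^ja$ reduces to a nonzero element of
trace zero in $\F_{p^n}$. This has distinct conjugates, since $n$ is prime.
Hence
\begin{equation}\label{d.regular}
H_v(a)=p^{jn(n-1)}.
\end{equation}
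There are at most $p^{j(n-1)}$ elements of level $j$, so by
(\ref{d.Parseval}) they contribute $O(p^{3j(n-1)/2}m_j^{1/2})$. For
$j\leq8$, we use $m_j^l\leq m_1^l\ll p^{-(n^2-1)/2}$, which follows from
Lemma~\ref{L.spread}. For $j>8$, note that $u$ and $y$ modulo $p^j$
determine $u'\cdot z$ modulo $p^{j-4}$, so that
$m_j\leq4p^{-(j-4)n(n-1)}$. By (\ref{d.constants}), level $j$ contributes
$O(p^{-j})$ in both cases.
\end{proof}

\section{Sums over rational points}\label{S.sums}

We shall use two standard facts \cite{PR}: the space
$\mathcal X=G(F)\backslash G(\A)$ is compact, and $G(F)$ is dense in
$G(\A_f)$. Normalize Haar measures so that each $U_v$, and $\mathcal X$,
has volume $1$.

Assume $K$ admissible. Let $S$ be a finite set consisting of the
archimedean places and all places over certain rational primes, such that
every $v\notin S$ is good and satisfies (\ref{d.good}). Let $f_S\geq0$ be a
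smooth compactly supported function on $\prod_{v\in S}G(F_v)$. We assume
that $g_v\cdot z\in V_v$ for finite $v\in S$ and $g$ in the support of
$f_S$. This can be arranged by multiplying $z$ by an integer composed of
primes lying under $S$, which changes neither $Z$ nor the conditions
on~$S$.

Let $P$ be a large parameter, and choose distinct primes
$p_1,\dots,p_k\in[P,2P]$ satisfying (\ref{d.inert}). For $v\mid p_i$, let
$t_v$ be the characteristic function of $U_v\tau U_v$ divided by its
volume. By \cite[Chapter~V, \S2]{Mac}, that volume is
$\asymp P^{(n^2-1)/2}$. For $j\leq k$ put
\[
Q_j=(p_1\cdots p_j)^2,\qquad
f_j=f_S\otimes\bigotimes_{v\mid p_1\cdots p_j}t_v\otimes
\bigotimes_{\text{other }v}1_{U_v}.
\]
Write $Q=Q_k$ and $f=f_k$. Note that $Q_j\,\gamma\cdot z\in V$ for
$\gamma\in G(F)$ in the support of $f_j$.

\begin{lemma}\label{L.gap}
Let $\Sigma$ be a set of places dividing $p_1\cdots p_k$. On the space
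$L_0^2(\mathcal X)$ of functions with mean zero, the operator $T$ of right
averaging by $\bigotimes_{v\in\Sigma}t_v$ has norm
$\ll P^{-|\Sigma|n^2/5}$.
\end{lemma}

\begin{proof}
Consider first an irreducible unitary automorphic representation of
$D^\times(\A)$ on which $G(\A)$ acts nontrivially. By the
Jacquet--Langlands correspondence \cite[Theorem~5.1]{Bad}, it agrees at all
split places with a representation in the discrete spectrum of
$\GL_n(\A)$. The latter is not a character, by strong approximation. Since
$n$ is prime, it is therefore cuspidal \cite{MW}, and its local components
are unitary and generic.

Let $v\in\Sigma$ lie over $p$. A component at $v$ with $U_v$-fixed vectors
is a twist, by a unitary character, of an unramified representation. The
Satake parameters of a unitary generic unramified representation have
absolute values between $p^{-1/2}$ and $p^{1/2}$
\cite[Corollary~2.5]{JS}. The Satake transform of the double coset of
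$\tau$ is $p^{(n^2-1)/4}$ times a Laurent polynomial with bounded
coefficients and exponents in $\{-1,0,1\}$ \cite[Chapter~V, \S3]{Mac}. So
$t_v$ acts with norm $\ll p^{-(n^2-1)/4+n/2}\leq p^{-n^2/5}$. These bounds
multiply over $v\in\Sigma$.

Now let $D^\times(\A)^1$ be the group of adeles whose reduced norm has
absolute value $1$. The compact space $D^\times\backslash D^\times(\A)^1$
is fibered by compact $G(\A)$-orbits, and $T$ acts fiberwise. We have shown
that the stated bound holds on the functions having mean zero on every
orbit. So it holds on $L^2_0$ of almost every orbit. In particular it holds
for the orbit of some adele $g$ with $g_v\in\GL_n(\Z_p)$ for all
$v\in\Sigma$. Right translation by $g$ identifies $\mathcal X$ with this
orbit and commutes with~$T$.
\end{proof}

For $b\in\g_\R$ define
\begin{equation}\label{d.B}
\|w\|_b=|w|+|[b,w]|,\qquad B_b=\{w\in D_\R\mid\|w\|_b\leq1\}.
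\end{equation}
This norm is submultiplicative. The reciprocal of $\vol(B_b)$ is the
archimedean analog of $H(a)$.

\begin{proposition}\label{P.equi}
Let $\Sigma$ be a set of places dividing $p_1\cdots p_j$, and
$W=\prod W_v$ an open subgroup of $U$ with $W_v=U_v$ for $v\in\Sigma$. Let
$\psi$ be a left $W$-invariant function on $G(\A_f)$ with $|\psi|\leq1$,
independent of the components in $\Sigma$. Let $b\in\g_\R$, and put
$\phi(g)=f_j(g)\,\psi(g_f)\,e(\langle b,g_\infty\cdot z\rangle)$. Then
\[
\sum_{\gamma\in G(F)}\phi(\gamma)-\int_{G(\A)}\phi\ \ll\
[U:W]\,\vol(B_b)^{-1}P^{-|\Sigma|n^2/5}.
\]
\end{proposition}

\begin{proof}
Write $\eta=P^{-|\Sigma|n^2/5}$. Shrinking $W$ by a bounded index, we may
assume that $f_j$ is left $W$-invariant.

Choose a basis $Y_1,\dots,Y_N$ of $\g_\R$ with
$\|\sum x_iY_i\|_b\asymp\max|x_i|$. By submultiplicativity its structure
constants are bounded independently of $b$. Let $\Omega$ be the image of a
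fixed small cube under $x\mapsto\exp(\sum x_iY_i)$. In these coordinates,
the left and right invariant vector fields defined by the $Y_i$ have
uniformly bounded derivatives and are close to the coordinate fields. Haar
measure is $\asymp\vol(B_b)\,dx$. Put $m=\vol(B_b)\vol(W)$. Sobolev's
inequality on the cube gives
\begin{equation}\label{d.Sob}
\sup|h|\ \ll\ m^{-1/2}\textstyle\sum_{|I|\leq N}\|Y^Ih\|_{L^2(\mathcal X)}
\end{equation}
for smooth right $W$-invariant functions $h$ on $\mathcal X$, where $Y^I$
runs over words in the $Y_i$. Here we have used the compactness of
$\mathcal X$: the maps $g\mapsto xg$ from a fixed compact set to
$\mathcal X$ have fibers of size bounded independently of~$x$.

Suppose that $\varphi$ is supported in $\Omega$, and that its derivatives
of each order in these coordinates are $O(1)$. Put
$\Phi=\varphi\otimes\bigotimes_{v\notin\Sigma}1_{W_v}\otimes
\bigotimes_{v\in\Sigma}t_v$. The function
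$\sum_\gamma\Phi(x^{-1}\gamma y)-\int\Phi$ is the kernel of an operator on
$L^2(\mathcal X)$ of norm $O(m\eta)$, by Lemma~\ref{L.gap}. The same holds
after applying $Y^I$ in $x$ and $Y^J$ in $y$, since this only replaces
$\varphi$ by one of its derivatives. Applying (\ref{d.Sob}) in each
variable, we get
\begin{equation}\label{d.kernel}
\textstyle\sum_\gamma\Phi(x^{-1}\gamma y)-\int\Phi\ \ll\ \eta
\qquad\text{for all }x,y\in G(\A).
\end{equation}

It remains to decompose $\phi$. Let $\chi$ be the product of a fixed
nonnegative bump function on the cube with
$\bigotimes_{v\notin\Sigma}1_{W_v}$, so that $\int\chi\asymp m$. Letting
$g_0$ range over adeles with trivial components in $\Sigma$, we have
\[
\phi(g)=\Bigl(\int\chi\Bigr)^{-1}\int\chi(gg_0^{-1})\,\phi(g)\,dg_0.
\]
The integrand has the form $c(g_0)\,\Phi_{g_0}(gg_0^{-1})$, with
$\int|c|\ll1$ and $\Phi_{g_0}$ as in the last paragraph. The only point to
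check is the bound on the derivatives of the phase
$\langle h^{-1}\cdot b,\,g_{0,\infty}\cdot z\rangle$ for $h\in\Omega$. Here
$g_{0,\infty}$ lies in a fixed compact set, and for $h=\exp Y$ we have
$h^{-1}\cdot b-b=\sum_{r\geq1}(-\mathrm{ad}\,Y)^rb/r!$. This has bounded
derivatives because all $Y_i$ and $[Y_i,b]$ are bounded. Now
(\ref{d.kernel}) bounds the total error by $O(\eta/m)$.
\end{proof}

\section{A mean value estimate, and the minor arcs}\label{S.minor}

We first factor the rational points in the support of $f$. Consider the
cosets $gU$ contained in the double coset of $U$ which is $U_v\tau U_v$ at
each $v\mid p_i$ and $U_v$ elsewhere. By the two facts recalled in
\S\ref{S.sums}, each has a representative in $G(F)$ whose archimedean
component lies in a fixed compact set. Let $A_i$ be a set of such
representatives. Then $|A_i|\asymp P^{N/2}$, and
$p_i\gamma^{\pm1}\in\OO$ for $\gamma\in A_i$.

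Removing one factor at a time from the left, we can write every
$\gamma\in G(F)$ in the support of $f$ as
\begin{equation}\label{d.factor}
\gamma=\gamma_k\cdots\gamma_1\gamma_0\qquad(\gamma_i\in A_i).
\end{equation}
Here $A_0$ is a finite set independent of $P$, whose elements lie in $U_v$
for $v\notin S$ and carry $z$ into $V$. Distinct tuples have distinct
products, and every product (\ref{d.factor}) satisfies
$f(\gamma)=f_S(\gamma)/(|A_1|\cdots|A_k|)$.

Regard the $\gamma_i\in A_i$ as independent uniformly distributed random
variables, and put
\[
z_j=Q_j(\gamma_j\cdots\gamma_0)\cdot z\in V,\qquad
T_j(\theta)=\E\,e(\langle\theta,z_j\rangle),\qquad
I_j(m)=\int_{\g_\R/V^*}|T_j|^{2m}.
\]
All tori are given measure $1$. We have $|z_j|\ll Q_j$. The integral
$I_j(m)$ is the probability that the sum of $m$ independent copies of $z_j$
equals the sum of $m$ others.

\begin{proposition}\label{P.mean}
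For $1\leq j\leq k$ we have $I_j(jl)\ll Q_j^{-N}P^{81N}$.
\end{proposition}

\begin{proof}
Let $j>40$ and $p=p_j$. We claim that for all $m\geq1$,
\begin{equation}\label{d.step}
I_j(m+l)\ \ll\ p^{-2N+4\varepsilon N}\,I_{j-1}(m).
\end{equation}
Since $I_j\leq1$ for $j\leq40$, and $4\varepsilon k=1$, the proposition
follows by iterating this.

Let us first bound the law of $z_j$ modulo $p^4V$. Replace $f_S$ by a fixed
function which is $\geq1$ on all products $\gamma_j\cdots\gamma_0$. Apply
Proposition~\ref{P.equi} with $b=0$, with $\psi$ detecting a given residue
of $Q_j\,g\cdot z$ modulo $p^4V$, with $W$ the principal congruence
subgroup of level $p^4$, and with $\Sigma$ the set of all places over
$p_1\cdots p_{j-1}$. The error is $\ll P^{4N-8dn^2}\ll p^{-4N}$. Hence the
law in question is at most a constant times the sum of the uniform measure
and a unit dilate of $\bigotimes_{v\mid p}\lambda_v$. By
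Lemma~\ref{L.spread}, it follows that
\begin{equation}\label{d.atoms}
\Pr(w\in\text{a given coset of }p^4V)\ \ll\ p^{-4N(1-\varepsilon)},
\end{equation}
where $w$ is a sum of $l$ independent copies of $z_j$ minus the sum of $l$
more.

For $\gamma\in A_j$ let $M$ be the endomorphism $y\mapsto p^2\gamma\cdot y$
of $V$, and $M^*$ its adjoint. We have $[V:MV]=p^{2N}$ and
$MV\supseteq p^4V$. So (\ref{d.atoms}) gives
$\Pr(w\in MV)\ll p^{-2N+4\varepsilon N}$. Moreover
$T_j(\theta)=\E_M\,T_{j-1}(M^*\theta)$, so by convexity
\[
I_j(m+l)\ \leq\ \E_M\int|T_{j-1}(M^*\theta)|^{2m}\,|T_j(\theta)|^{2l}\,
d\theta\ =\ \E_M\Pr(Mw'+w=0).
\]
Here $w'$ is a sum of $m$ copies of $z_{j-1}$ minus the sum of $m$ more,
independent of $w$. The event $Mw'+w=0$ requires that $w\in MV$, and then
determines $w'$. By Fourier inversion, each value of $w'$ has probability
at most $I_{j-1}(m)$. This proves~(\ref{d.step}).
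\end{proof}

The exponential sum that we must estimate is
\begin{equation}\label{d.Theta}
\Theta(\alpha)=\sum_{\gamma\in G(F)}f(\gamma)\,
e(\langle\alpha,Q\,\gamma\cdot z\rangle)
\qquad(\alpha\in\kk_\R/\Lambda).
\end{equation}

\begin{definition}\label{D.major}
Put $L=P^{1201dn^2}$. The set of \emph{major arcs}
$\M\subseteq\kk_\R/\Lambda$ consists of the classes of the elements
$a+\beta$, where $a\in\kk$ and $\beta\in\kk_\R$ satisfy
\[
H(a)\leq L,\qquad\vol(B_{Q\beta})\geq L^{-1}.
\]
\end{definition}

\begin{lemma}\label{L.approx}
Let $\alpha\in\kk_\R$ and $X\asymp P^{1200}$. Suppose there are $u,w\in\OO$
with $u\notin K$, $|u|\leq X$, and $|[\alpha,u]-w|\leq X/Q$. Then, for
large $P$, the class of $\alpha$ lies in $\M$.
\end{lemma}

\begin{proof}
Let $E$ be the normal closure of $K/F$, and fix an isomorphism
$D\otimes_FE\cong M_n(E)$ making $K$ diagonal. The entries $u_{ij}$ and
$w_{ij}$ have bounded denominators. Some off-diagonal entry of $u$ is
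nonzero. The Galois group fixes $u$ and permutes the diagonal idempotents
$2$-transitively, so all the off-diagonal entries are nonzero.

Each embedding $E\to\mathbb C$ gives a homomorphism
$D_\R\to M_n(\mathbb C)$ under which $\alpha$ is diagonal, and
$w_{ij}=(\alpha_i-\alpha_j)u_{ij}+O(X/Q)$. Hence for distinct $i,j,h$, all
conjugates of the algebraic numbers
\[
w_{ii},\qquad w_{ij}u_{ji}+w_{ji}u_{ij},\qquad
w_{ij}u_{jh}u_{hi}+w_{jh}u_{hi}u_{ij}+w_{hi}u_{ij}u_{jh}
\]
are $O(X^3/Q)=o(1)$. As their denominators are bounded, they are zero. Thus
$w_{ij}/u_{ij}$ has the form $a_i-a_j$, and $w\in[\kk,u]\otimes_FE$. Since
$w\in D$, it follows that $w=[a,u]$ with $a\in\kk$. Put $\beta=\alpha-a$.
Then $u\in\OO_a$ and $\|u\|_{Q\beta}\leq2X$.

Because all off-diagonal entries of $u$ are nonzero, $D=K+KuK$. So $D$ has
a $\Q$-basis consisting of elements of the forms $\kappa$ and
$\kappa u\kappa'$, with $\kappa,\kappa'$ in a fixed $\Z$-basis of
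$K\cap\OO$. These elements lie in $\OO_a$ and have
$\|\ \|_{Q\beta}$-norm $O(X)$. They generate a sublattice of $\OO$, whose
index is between $1$ and $O(X^{dn^2})$. Hence $H(a)\ll X^{dn^2}$ and
$\vol(B_{Q\beta})\gg X^{-dn^2}$.
\end{proof}

\begin{proposition}\label{P.minor}
Uniformly for $\alpha\notin\M$, we have $\Theta(\alpha)=o(Q^{-\rho})$ as
$P\to\infty$.
\end{proposition}

\begin{proof}
Put $h=k-300$, $R=Q_h$, and $r=p_{h+1}\cdots p_k\asymp P^{300}$, so that
$Q=r^2R$. Split (\ref{d.factor}) as $\gamma'\gamma''$, where
$\gamma'=\gamma_k\cdots\gamma_{h+1}$, and put
$\theta(\gamma')=r^2\gamma'^{-1}\cdot\alpha\in\g_\R/V^*$. Then
\[
\Theta(\alpha)=|A_0|\ \E\,f_S(\gamma'\gamma'')\,
e(\langle\theta(\gamma'),z_h\rangle).
\]
The $S$-components of $\gamma'$ and $\gamma''$ lie in fixed compact sets.
By a partition of unity and Fourier series, $f_S(\gamma'\gamma'')$ is there
a linear combination, with absolutely summable coefficients independent of
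$P$, of products $c'(\gamma')c''(\gamma'')$ with $|c'|,|c''|\leq1$. So it
suffices to bound $\E|T(\theta(\gamma'))|$, where
$T(\theta)=\E\,c''(\gamma'')e(\langle\theta,z_h\rangle)$.

Suppose that two values $g_1,g_2$ of $\gamma'$ give points $\theta(g_1)$,
$\theta(g_2)$ in one ball of radius $1/R$. Multiply the relation
\[
r^2(g_1^{-1}\alpha g_1-g_2^{-1}\alpha g_2)\in V^*+O(1/R)
\]
on the left by $rg_1\in\OO$ and on the right by $rg_2^{-1}\in\OO$. If $c$
is a fixed positive integer with $cV^*\subseteq\OO$, we find that
$u=cr^4g_1g_2^{-1}\in\OO$ satisfies $|u|\ll r^4$ and
$[\alpha,u]\in\OO+O(r^4/Q)$. By Lemma~\ref{L.approx}, $u\in K$. So
$r^2g_1g_2^{-1}$ is an element of $K\cap\OO$ of norm $O(r^2)$, and given
$g_1$ there are $O(r^{2dn})$ choices for $g_2$. Since $\gamma'$ takes
$\asymp P^{150N}$ values, we conclude that
\begin{equation}\label{d.ball}
\Pr(\theta(\gamma')\in\text{a given ball of radius }1/R)\ \ll\
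P^{600dn-150N}\ \leq\ P^{-100N}.
\end{equation}

Put $m=hl$. The trigonometric polynomial $T^m$ has frequencies $O(R)$. So
it equals its convolution with $R^N\omega(R\theta)$, for a fixed Schwartz
function $\omega$ on $\g_\R$. By the Cauchy--Schwarz inequality,
$|T|^{2m}$ is then at most a constant times its convolution with
$R^N|\omega(R\theta)|$. Combining this with (\ref{d.ball}) and
Proposition~\ref{P.mean}, we get
\[
\E\,|T(\theta(\gamma'))|^{2m}\ \ll\ P^{-100N}R^N\int|T|^{2m}\ \leq\
P^{-100N}R^NI_h(m)\ \ll\ P^{-19N}.
\]
Hence $\Theta(\alpha)\ll P^{-9N/(kl)}$. On the other hand
$Q^\rho\asymp P^{2k\rho}$, and $N=(n+1)\rho$. So it suffices that
$n+1>2k^2l/9$, which holds by (\ref{d.constants}).
\end{proof}

\section{Back to commutators}\label{S.back}

We can now prove the local-global principle.

\begin{theorem}\label{T.Hasse}
Let $D$ be a central division algebra of prime degree $n>10^{23}$ over a
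number field $F$. Let $z\in D$ be nonzero of reduced trace zero, and let
$K\subseteq D$ be an admissible maximal subfield. If the variety
\[
Z=\{g\in\SL_1(D)\mid gzg^{-1}\perp K\}
\]
has a point over every completion of $F$, then it has a point over $F$. In
fact, $Z(F)$ is dense in $\prod_vZ(F_v)$.
\end{theorem}

\begin{proof}
Take $S$ as in \S\ref{S.sums}, containing any prescribed finite set of
places, and choose $g_v\in Z(F_v)$ for $v\in S$. Let $f_S$ be a product of
functions of integral $1$ which are positive at the $g_v$ and supported in
small neighborhoods of them. By Lemma~\ref{L.smooth} we may assume that
$g\mapsto\pi(g\cdot z)$ is a submersion on these neighborhoods.
Orthogonality of characters gives
\begin{equation}\label{d.count}
\sum_{\gamma\in Z(F)}f(\gamma)=\int_{\kk_\R/\Lambda}\Theta(\alpha)\,
d\alpha.
\end{equation}
It suffices to show that this is positive for large $P$. By
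Proposition~\ref{P.minor}, the complement of $\M$ contributes
$o(Q^{-\rho})$.

Let $g\in G(\A)$ be random with density $f$. Let $\nu_\infty$ be the law of
$g_\infty\cdot z$, and for finite $v$ let $\nu_v$ be the law of
$Q\,g_v\cdot z$. For $a\in\kk/\Lambda=\bigoplus_v\kk_v/\Lambda_v$ and
$\beta\in\kk_\R$, put
\[
J(a,\beta)=\hat\nu_\infty(Q\beta)\textstyle\prod_{v<\infty}\hat\nu_v(a).
\]
We claim that if $a$ and $\beta$ are as in Definition~\ref{D.major}, then
\begin{equation}\label{d.major}
\Theta(a+\beta)=J(a,\beta)+o(Q^{-\rho}),
\end{equation}
uniformly. Apply Proposition~\ref{P.equi} with $j=k$, $b=Q\beta$, and
$\psi(g_f)=\prod_ve(\langle a,Q\,g_v\cdot z\rangle)$ on the support of $f$.
Take for $W$ the intersection of $U$ with the unit group of the profinite
completion of $\OO_a$. In a $\Z_p$-order of bounded rank, the proportion of
units is bounded below. So $[U:W]$ is at most $H(a)$ times a bounded factor
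for each prime dividing $H(a)$, whence $[U:W]\ll L^2$.

Take for $\Sigma$ the set of places $v\mid p_1\cdots p_k$ with
$a\in\Lambda_v$. By (\ref{d.regular}), each of the other places over these
primes contributes at least $P^{n(n-1)}$ to $H(a)$. Hence
$|\Sigma|\geq(k-2402)d$. The error is therefore
$\ll L^3P^{-(k-2402)dn^2/5}\leq P^{-dn^2}$, which proves (\ref{d.major}).

Now consider the factors of $J$. Since our maps are submersions,
$\pi_*\nu_\infty$ has a smooth compactly supported density which is
positive at $0$. So $\hat\nu_\infty$ is integrable over $\kk_\R$, with
positive integral. Likewise, for finite $v\in S$, the function $\hat\nu_v$
has finite support in $\kk_v/\Lambda_v$ and positive sum. For $v\notin S$
we have $\hat\nu_v(0)=1$, and the remaining terms are bounded by
Lemma~\ref{L.Hecke} if $v\mid p_1\cdots p_k$, and by (\ref{d.good})
otherwise. The dilations by $v$-adic units coming from $Q$ only permute the
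terms of these sums, preserving levels. Consequently
\begin{equation}\label{d.main}
\sum_{a\in\kk/\Lambda}\int_{\kk_\R}J(a,\beta)\,d\beta\ \geq\
\sigma\,Q^{-\rho},
\end{equation}
with $\sigma>0$ independent of $P$. For the same reasons, we can fix an
integer $m$ such that for large $P$, the sum and integral of $|J|$ outside
the region
\begin{equation}\label{d.region}
m!\,a=0,\qquad|Q\beta|\leq m
\end{equation}
is at most $\sigma Q^{-\rho}/2$.

For large $P$, the pairs in (\ref{d.region}) give distinct points
$a+\beta$ of $\M$. For every other point of $\M$ choose, measurably, one
pair as in Definition~\ref{D.major}. Then (\ref{d.major}) and
(\ref{d.main}) show that the integral of $\Theta$ over $\M$ has real part
at least $(\sigma/2-o(1))Q^{-\rho}$. So (\ref{d.count}) is positive.
\end{proof}

\begin{theorem}\label{T.main}
Let $D$ be a central division algebra of prime degree $n>10^{23}$ over a
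number field. Then every element of $D$ of reduced trace zero has the form
$xy-yx$ with $x,y\in D$.
\end{theorem}

\begin{proof}
Let $z\neq0$ have reduced trace zero. Conjugating $z$ does not affect the
conclusion. So by Proposition~\ref{P.local}, we may assume that $Z$ has
points over all completions, for some admissible $K$. Now apply
Theorem~\ref{T.Hasse} and Lemma~\ref{L.perp}.
\end{proof}

\section{Applications to Lie algebras}\label{S.Lie}

Together with the results of \cite{AR}, Theorem~\ref{T.main} covers all
inner forms of $\mathfrak{sl}_m$ for many squarefree~$m$.

\begin{corollary}\label{C.Lie}
Let $m>1$ be a squarefree integer each of whose prime factors is $2$, $3$,
or greater than $10^{23}$. Let $A$ be a central simple algebra of degree
$m$ over a number field $F$. Then every element of the simple Lie algebra
$[A,A]$ is a single bracket of elements of $[A,A]$.
\end{corollary}

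\begin{proof}
We have $[A,A]=\ker(\Trd)$ and $A=F\oplus[A,A]$. So it suffices to write
each $z$ of reduced trace zero as a commutator in $A$. If $A$ is not a
division algebra, this is done in \cite{AR}. For a division algebra we show
by induction that $z$ is orthogonal to a maximal subfield, which suffices
by the proof of Lemma~\ref{L.perp}. For prime $m$ this follows from
Theorem~\ref{T.main}, or from \cite{AR} if $m\leq3$.

Otherwise write $A=A_1\otimes_FA_2$, with $A_1$ of prime degree. The
orthogonal projection of $z$ to $A_1$ has reduced trace zero, so $z$ is
orthogonal to a maximal subfield $K_1$ of $A_1$. Let $z'$ be the orthogonal
projection of $z$ to the centralizer $K_1\otimes_FA_2$ of $K_1$. This is a
central division algebra of smaller degree over the number field $K_1$.
Since $z'\perp K_1$, the reduced trace of $z'$ over $K_1$ is zero. By
induction $z'$, and hence $z$, is orthogonal to a maximal subfield of
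$K_1\otimes_FA_2$, and such a field is maximal in~$A$.
\end{proof}

\section{Can the assumptions on $n$ and $F$ be weakened?}\label{S.further}

We have not tried to optimize the constant $10^{23}$, and we prove nothing
for the primes from $5$ up to that bound. The proof of
Proposition~\ref{P.minor} saves a fixed small power of the number
$Q^{N/4}$ of terms, where a saving of $Q^\rho$ is needed. For $n=5$ even
square-root cancellation would not supply this. So the smallest primes call
for a different family of conjugates, or a different idea.

The primality of $n$ was used in the local results
(Lemmas~\ref{L.smooth}--\ref{L.good}, \ref{L.spread} and~\ref{L.Hecke}),
often through the fact that $z$ has distinct eigenvalues. It was also used
in Lemma~\ref{L.gap}. We expect Theorem~\ref{T.main} to hold in all large
degrees, but have not proved this.

Jang's example \cite{Jang} shows that in composite degree some restriction
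on the field is needed. We do not know whether one is needed in prime
degree. Over arbitrary fields, the question contains Albert's cyclicity
problem. Indeed, in characteristic $n$ the identity element of a division
algebra of degree $n$ has reduced trace zero, and it is a commutator
exactly when the algebra is cyclic. That problem has only now been solved
for $n=5$, by Belmans and Van den Bergh~\cite{BV}.

\end{document}
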